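\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dif}{\mathrm d}
\newcommand{\E}{\mathbf E}
\newcommand{\mT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

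\begin{document}

\title[Anomalous dissipation for stochastic 3D NSE]{Anomalous dissipation and the
Kolmogorov 4/5 law for stochastic 3D Navier--Stokes equations with
spectrum-preserving multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three dimensional Navier--Stokes equations on the torus, stirred by
a fixed smooth random force and perturbed by a multiplicative noise which conserves,
path by path, the energy in every eigenspace of the Laplacian. Neither term depends
on the viscosity $\nu$, and only the convective nonlinearity can move energy between
scales. For an explicit family of such noises we prove the zeroth law of turbulence:
as $\nu\to0$, the energy of every stationary solution stays bounded while its
dissipation rate stays bounded from below. We deduce the Kolmogorov 4/5 law for
$\sqrt\nu\ll\ell\ll1$, with no hypothesis on the solutions, and we determine the exact
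Sobolev exponent of the inertial range. The proof rests on a sign in the averaged
triad interactions and on a Lyapunov function which does not depend on $\nu$.
\end{abstract}

\subjclass[2010]{60H15; 35R60; 35Q30; 76F02}
\keywords{stochastic Navier--Stokes equations, multiplicative noise, stationary
solutions, anomalous dissipation, Kolmogorov 4/5 law}
\maketitle
\tableofcontents

\section{Introduction}

The object of this paper is the system
\begin{equation}\label{1}
\begin{aligned}
\dif u+\dv(u\otimes u)\,\dif t+\nabla \pi\,\dif t&=\nu\Delta u\,\dif t+G(u)\,\dif W+\dif\cN(u),\\
\dv u&=0,
\end{aligned}
\end{equation}
on $\mT^3=(\mathbb R/2\pi\mathbb Z)^3$, with viscosity $\nu\in(0,1]$. The force
$G(u)\dif W$ supplies energy at large scales. The multiplicative noise $\cN$, defined
in \eqref{noise}, leaves the energy spectrum of $u$ unchanged.

Many stationary solutions of the stochastic Navier--Stokes equations are now known.
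Building on Buckmaster and Vicol \cite{BV19}, Hofmanov\'a, Zhu and Zhu proved
non-uniqueness in law \cite{HZZ24} and, for additive noise, non-uniqueness of ergodic
stationary solutions \cite{HZZ22}. L\"u and Zhu \cite{LZ25} obtained both results for
a general multiplicative noise. These solutions come from convex integration. They
are not known to have finite viscous dissipation, and their mean energy can be any
sufficiently large number.

The main reason to study stationary solutions is that they should describe developed
turbulence, see the discussion in \cite{HZZ22}. There the energy is not a free
parameter, and Kolmogorov's theory \cite{Kol41} makes three predictions for a fixed
force and $\nu\to0$. The energy remains bounded although the dissipation rate
$\varepsilon=\nu\E\|\nabla u\|_{L^2}^2$ does not vanish. This is anomalous
dissipation, or the zeroth law. The third order longitudinal structure function is
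$-\frac45\varepsilon\ell$ over a growing range of scales $\ell$. Finally, the energy
spectrum follows a power law.

For the stationary martingale solutions of Flandoli and Gatarek \cite{FG95}, the energy
balance only gives $\E\|u\|_{L^2}^2\lesssim\nu^{-1}$. Bedrossian, Coti Zelati,
Punshon-Smith and Weber \cite{BCPW19} derived the 4/5 law from the hypothesis
$\nu\E\|u\|_{L^2}^2\to0$. Anomalous dissipation and versions of the 4/5 law have been
established for special solutions with specially built forces which depend on $\nu$
\cite{BD23,Che23,HPZZ23}. More is known when the cascade is linear, that is, produced
by a prescribed velocity field or by a transport noise \cite{AV25,BBP22,GGM24,Row24},
and when the nonlinearity is replaced by that of a dyadic model \cite{CF09,FGV16}.

Here we keep the full nonlinearity and add a noise which cannot produce a cascade by
itself. We prove the first two predictions for every stationary solution, and the third
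in the form of a sharp Sobolev exponent. To our knowledge, this is the first proof of
the zeroth law and of the 4/5 law for stationary solutions of a three dimensional
Navier--Stokes system in which no term other than $\nu\Delta u$ depends on $\nu$ and the
whole energy flux is carried by the convective term. We do not treat the case $\cN=0$,
see Remark \ref{r:scope}.

\subsection{Main results}

Let $H$ be the space of real, mean free and divergence free vector fields in $L^2$. We
write $\|\cdot\|_r$ for the $L^r$ norm with respect to the normalized Lebesgue measure.

The signed permutations of the coordinates split $\mathbb Z^3\setminus\{0\}$ into
orbits $O$. Each orbit has between $6$ and $48$ elements, all of the same length $k_O$.
Let $H_O\subset H$ be the space of fields with Fourier support in $O$, let
$d_O=2\,\#O$ be its dimension, and let $u_O$ be the projection of $u$ on $H_O$. Given
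$\eta>0$, let $\cA_O$ consist of the following skew-symmetric operators on $H_O$,
extended by zero to $H$:
\begin{itemize}
\item for each pair $\{k,-k\}\subset O$, one operator which multiplies $\hat u(\pm k)$ by
$\pm i$ and annihilates the other modes;
\item the operators $(\frac{\eta}{d_O-1})^{1/2}(f_i\otimes f_j-f_j\otimes f_i)$, $i<j$,
where $(f_i)$ is an orthonormal basis of $H_O$.
\end{itemize}
Then $\sum_{A\in\cA_O}A^2u=-(1+\eta)u_O$. For parameters $\alpha<1$ and $\kappa\geq1$ set
\begin{equation}\label{rate}
\Gamma_O(u)=U\big(\kappa\,k_O^{2\alpha}+\kappa^{-1}\rho^{12}\big),\qquad
U=(1+\|u\|_2^2)^{1/2},\qquad \rho=\|u\|_{12}/U.
\end{equation}
Let $W$ be a cylindrical Wiener process on $\ell^2$, and let $\beta^A$ be Brownian
motions independent of each other and of $W$. The noise is, in It\^o form,
\begin{equation}\label{noise}
\dif\cN(u)=\sum_O\Big(\sqrt{2\Gamma_O(u)}\sum_{A\in\cA_O}Au\,\dif\beta^A
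-(1+\eta)\Gamma_O(u)\,u_O\,\dif t\Big).
\end{equation}
It moves each $u_O$ by a Brownian rotation run at speed $\Gamma_O(u)$. By It\^o's
formula it contributes neither a drift nor a martingale to $\|u_O\|_2^2$. In particular
it conserves every $H^\sigma$ norm. Since $\alpha<1$, its coefficient loses less than one
derivative, as in \cite{LZ25}, but it grows superlinearly in $u$.

We write $\|\cdot\|_{HS(E)}$ for the Hilbert--Schmidt norm of an operator from $\ell^2$ to $E$.

\begin{assumption}\label{a:G}
The map $G$ is bounded and Lipschitz from $H$ to the Hilbert--Schmidt operators
$\ell^2\to H\cap H^4$, and
$\varepsilon_0:=\frac12\inf_u\|G(u)\|_{HS(H)}^2>0$.
\end{assumption}

\begin{assumption}\label{a:par}
We have $1-\delta_0\leq\alpha<1$, $0<\eta\leq\delta_0$ and $\kappa\geq\kappa_0$. Here
$\delta_0\in(0,\frac1{50}]$ is the absolute constant of Proposition \ref{p:sign}, and
$\kappa_0=\kappa_0(\alpha,\eta)$ is the constant of Proposition \ref{p:lyap}.
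\end{assumption}

Thus $\cN$ depends neither on $\nu$ nor on $G$. Both assumptions are in force in the
statements below.

\begin{definition}
A solution of \eqref{1} is an adapted process with continuous paths in $H\cap H^4$ which
satisfies the Helmholtz projection of \eqref{1} in $H^2$. It is stationary if its law is
invariant under time shifts.
\end{definition}

\begin{proposition}\label{p:exist}
For every $\nu\in(0,1]$ and $u_0\in H\cap H^4$, equation \eqref{1} has a unique global
solution. These solutions form a Feller process on $H\cap H^4$, which has an ergodic
invariant measure. In particular, stationary solutions exist.
\end{proposition}

For $\ell>0$, the third order longitudinal structure function is
\[
S(\ell;u)=\frac1{4\pi}\int_{\mathbb S^2}\int_{\mT^3}
\big((u(x+\ell n)-u(x))\cdot n\big)^3\,\dif x\,\dif n.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
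There exist $C,\nu_0>0$ such that every stationary solution of \eqref{1} with
$\nu\leq\nu_0$ satisfies the zeroth law
\begin{equation}\label{zeroth}
C^{-1}\leq\E\|u\|_2^2\leq C,\qquad
\varepsilon:=\nu\E\|\nabla u\|_2^2=\tfrac12\E\|G(u)\|_{HS(H)}^2\geq\varepsilon_0,
\end{equation}
and the 4/5 law
\begin{equation}\label{45}
\Big|\frac{\E S(\ell;u)}{\ell}+\frac45\varepsilon\Big|
\leq C\Big(\ell^2+\frac{\nu}{\ell^2}\Big),\qquad \ell>0.
\end{equation}
\end{theorem}

The next theorem identifies the regularity which survives as $\nu\to0$. It corresponds
to an energy spectrum $E(k)\sim k^{\alpha-2}$.

\begin{theorem}\label{thm:spec}
Let $\sigma_*=(1-\alpha)/2$. There exist $\nu_0>0$ and constants $C_\sigma$ such that
every stationary solution with $\nu\leq\nu_0$ satisfies
\[
\E\|u\|_{H^\sigma}^4\leq C_\sigma\quad\text{if }\sigma<\sigma_*,\qquad
\E\|u\|_{H^\sigma}^4\geq C_\sigma^{-1}\nu^{-2(\sigma-\sigma_*)}
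\quad\text{if }\sigma_*<\sigma\leq\tfrac12.
\]
\end{theorem}

\begin{corollary}\label{c:euler}
Let $\nu_n\to0$ and let $\mu_n$ be the fixed-time law of a stationary solution with
viscosity $\nu_n$. A subsequence of $(\mu_n)$ converges weakly on $H\cap L^{12}$. Every
limit $\mu$ is a stationary statistical solution of \eqref{1} with $\nu=0$: the generator
\eqref{gen} with $\nu=0$ satisfies $\int\cG\Phi\,\dif\mu=0$ whenever $\Phi$ is a smooth
compactly supported function of finitely many Fourier modes. Moreover,
\[
\Big|\int S(\ell;u)\,\dif\mu+\frac45\varepsilon\ell\Big|\leq C\ell^3\quad(\ell>0),
\qquad \varepsilon=\frac12\int\|G(u)\|_{HS(H)}^2\,\dif\mu\geq\varepsilon_0.
\]
\end{corollary}

\begin{remark}\label{r:scope}
These results do not settle the zeroth law for \eqref{1} without $\cN$. The noise is
strong and nonlocal, and its intensity depends on the solution. The factor $U$ in
\eqref{rate} keeps it faster than the convection at large amplitude, and the term
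$\rho^{12}$ keeps it faster on spatially concentrated fields. It also changes the spectral
exponent: Kolmogorov's $-5/3$ corresponds formally to $\alpha=1/3$, which is outside our
range. We neither prove nor need uniqueness of the stationary law.
\end{remark}

Let us describe the proof and the origin of its ingredients. We follow
$F(u)=\|u\|_{H^{-\delta}}^2$, which the force can only increase at a bounded rate.
Negative Sobolev norms were used in this way for the Kraichnan model in
\cite{CM23,GGM24}. The cubic flux of $F$ oscillates under $\cN$. We remove it by two
correctors, following the perturbed test function method \cite{PSV77}. What remains is
essentially a quadratic form in the energy spectrum, namely the transfer term of the
quasi-normal closures of Proudman and Reid \cite{PR54} and Orszag \cite{Ors70}. The
first new point is that this form is negative and coercive for every spectrum, although
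only the symmetries of the cube are available. The second is that the closure errors can
be absorbed uniformly in $\nu$ at a fixed noise intensity, by means of an $L^{24}$ estimate
which rules out spatial concentration.

The idea of adding a conservative noise to a Hamiltonian dynamics goes back to Olla,
Varadhan and Yau \cite{OVY93}. Noise acting on Fourier phases appears in derivations of
wave kinetic equations \cite{Fao20,ST21}. Proposition \ref{p:exist} is a by-product of our
estimates. For other noises which prevent or delay blow-up in three dimensions we refer to
\cite{Agr26,BMX25,FL21,JR26}.

Section \ref{sec:pre} collects notation and three tools. Section \ref{sec:transfer}
computes the averaged energy transfer and establishes its sign. In Section
\ref{sec:stationary} we state the two main estimates and derive all the results from them.
These estimates are proved in Section \ref{sec:estimates}. Appendix \ref{app} contains an
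elementary inequality.

\subsection{Examples}

\subsubsection{Additive forcing}
Assumption \ref{a:G} holds for $G\dif W=\sum_{i=1}^ng_i\dif W^i$ with smooth $g_i\in H$, not
all zero. Then $\varepsilon=\frac12\sum_i\|g_i\|_2^2$ does not depend on $\nu$. A single mode
such as $g_1=(\sin x_2,0,0)$ is enough. For this force, if either $\cN$ or the convective term
is deleted from \eqref{1}, there is a stationary solution supported on $|k|=1$ with mean
energy $\varepsilon/\nu$. Hence \eqref{zeroth} needs both terms.

\subsubsection{Multiplicative forcing}
Let $G(u)\dif W=g_0\dif W^0+\sum_{i\geq1}J\big(g_i(u(\cdot))\big)\dif W^i$. Here
$g_0\in H\cap H^4$ is nonzero, $J:L^2\to H\cap H^4$ is a bounded linear map, and
$g_i:\mathbb R^3\to\mathbb R^3$ satisfy $\sum_{i\geq1}\|g_i\|_{W^{1,\infty}}^2<\infty$.
Then Assumption \ref{a:G} holds.

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
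For vector fields we use $\|f\|_r^r=\sum_i\int|f^i|^r$ and
$\|f\|_{H^\sigma}=\|(-\Delta)^{\sigma/2}f\|_2$. Let $B(u)=\mathbb P\dv(u\otimes u)$, where
$\mathbb P$ is the Helmholtz projection. The letter $N$ runs over $1,2,4,\dots$. Let $\Pi_N$
be the projection on the modes $0<|k|_\infty\leq N$, and
\[
\Delta_N=\Pi_N-\Pi_{N/2},\qquad e_N=\|\Delta_Nu\|_2^2,\qquad M_s=\sum_NN^{2s}e_N^2.
\]
These projections are sums of projections on spaces $H_O$. By M.~Riesz's theorem they are
bounded on $L^r$, $1<r<\infty$, uniformly in $N$.

The constants $c$, $C$ and those in $\lesssim$ may depend on $\alpha$, $\eta$ and on the
exponent $\delta$ introduced below, but not on $\nu$, $\kappa$ or $G$. The constants $c_*$,
$C_*$ may also depend on $\kappa$ and $G$, but never on $\nu$.

For a functional $\Phi$ let $\cB\Phi(u)=-\Phi'(u)B(u)$ and $\partial_A\Phi(u)=\Phi'(u)Au$. Put
\[
\cL_O=\sum_{A\in\cA_O}\partial_A^2,\qquad \cL=\sum_Ok_O^{2\alpha}\cL_O,\qquad
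\cL^0=\sum_O\cL_O.
\]
If $G_i(u)$ denotes the $i$-th column of $G(u)$, the generator of \eqref{1} is
\begin{equation}\label{gen}
\cG\Phi=\cB\Phi+\kappa U\cL\Phi+\kappa^{-1}U\rho^{12}\cL^0\Phi
+\nu\Phi'(u)\Delta u+\frac12\sum_i\Phi''(u)(G_i,G_i).
\end{equation}
Since $\cB U=\partial_AU=0$, the first three operators commute with multiplication by powers
of $U$. As the orbits have bounded size,
\begin{equation}\label{pointwise}
\|u_O\|_\infty^2+\sum_{A\in\cA_O}\|Au\|_\infty^2\lesssim\|u_O\|_2^2.
\end{equation}

\subsection{The operator $\cL$}\label{sec:L}
Write $\cL_O=\cL_O^{\rm ph}+\eta\cL_O^{\rm rot}$ according to the two kinds of elements of
$\cA_O$. The operator $\cL_O^{\rm ph}$ is the Laplacian in the phases of the pairs $\pm k$. The
operator $(d_O-1)\cL_O^{\rm rot}$ is the spherical Laplacian of $H_O$, which has eigenvalue
$-j(j+d_O-2)$ on harmonic polynomials of degree $j$. Both are symmetric and nonpositive for the
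standard Gaussian measure on $H_O$, and both preserve the degree of a polynomial. They commute
with all rotations of the phases, hence with each other and with spatial translations.

By a \emph{monomial} we mean a product of components of $\hat u(k_1),\dots,\hat u(k_j)$ with
$k_1+\dots+k_j=0$. It has \emph{level} $N$ if $N/2<\max_i|k_i|_\infty\leq N$. A sum of such
monomials is a polynomial of level $N$. The level $N$ part of a sum of monomials $\Phi$ is
$\Phi(\Pi_Nu)-\Phi(\Pi_{N/2}u)$. If $\Phi$ is homogeneous of degree $j$, we put
\[
[\Phi]_r=\sup\{|\Phi(u)|:\ u\in H,\ \|u\|_r\leq1\}.
\]
By polarization, this also bounds the associated symmetric $j$-linear form, up to a constant.

\begin{lemma}\label{l:L}
Let $(j,r)=(3,3)$ or $(4,6)$, and let $\Phi$ have degree $j$ and level $N$. Then
\[
[\cL^0\Phi]_r\lesssim[\Phi]_r,\qquad [\cB\Phi]_{2r}\lesssim N[\Phi]_r.
\]
If $\Phi$ is a sum of eigenfunctions of $\cL$ with eigenvalues at most $-cN^{2\alpha}$, then
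$\cL^{-1}\Phi=-\int_0^\infty e^{t\cL}\Phi\,\dif t$ has level $N$ and
\[
[\cL^{-1}\Phi]_r\lesssim N^{-2\alpha}\log(2N)\,[\Phi]_r.
\]
\end{lemma}

\begin{proof}
Let $\xi=\sum_A\gamma_AAu$ with independent standard Gaussians $\gamma_A$. Then
$\cL^0\Phi(u)=-(1+\eta)j\Phi(u)+\E\Phi''(u)(\xi,\xi)$, and $\E\|\xi\|_r^2\lesssim\|u\|_2^2$ by
\eqref{pointwise}. This gives the first bound. The second follows from
$\|\Pi_NB(u)\|_r\lesssim N\|u\|_{2r}^2$.

We have $e^{t\cL}\Phi(u)=\E\Phi(R_tu)$, where $R_t$ acts by independent random rotations of the
spaces $H_O$. Its mean $\E R_t=e^{-(1+\eta)t(-\Delta)^\alpha}$ is a contraction of $L^r$. At each
point $x$, the field $R_tu-\E R_tu$ is a sum over $O$ of independent centered variables bounded by
$C\|u_O\|_2$. Hoeffding's inequality gives $\E\|R_tu-\E R_tu\|_r^r\lesssim\|u\|_2^r$. Hence
$[e^{t\cL}\Phi]_r\lesssim[\Phi]_r$ for all $t$.

Next split $\Phi$ according to its degrees in the variables $u_O$. There are at most $CN^{12}$
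pieces, and $\cL$ respects the splitting. Each piece is a polynomial on a sum of at most four spaces
$H_O$. On such a space the $L^r$ and $L^2$ norms are uniformly equivalent. So are the supremum on the
unit ball and the Gaussian $L^2$ norm of a polynomial of degree $j$. Therefore
\[
[e^{t\cL}\Phi]_r\lesssim\min\big(1,N^{12}e^{-cN^{2\alpha}t}\big)[\Phi]_r,
\]
and it remains to integrate in $t$.
\end{proof}

\subsection{A Bernstein inequality}
The following is a periodic form of an inequality from \cite{CMZ07}.

\begin{lemma}\label{l:bern}
If $f$ is a real trigonometric polynomial with Fourier support in $|k|>N/2$, then
$\int f^{23}(-\Delta)^\alpha f\geq cN^{2\alpha}\|f\|_{24}^{24}$.
\end{lemma}

\begin{proof}
Let $\delta_hf=f(\cdot+h)-f$. The singular integral formula for $(-\Delta)^\alpha$ and the
inequality $(a-b)(a^{23}-b^{23})\geq c(a-b)^{24}$ bound the left side from below by
$c\int_{\mathbb R^3}\|\delta_hf\|_{24}^{24}|h|^{-3-2\alpha}\dif h$. Take a Schwartz function $\psi$
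with integral one and Fourier support in $|k|<1/2$. Then $f=-\int N^3\psi(Nh)\delta_hf\,\dif h$. We
conclude by H\"older's inequality, since $N^3|\psi(Nh)|\lesssim N^{-2\alpha}|h|^{-3-2\alpha}$.
\end{proof}

\subsection{The K\'arm\'an--Howarth--Monin identity}
We use this classical identity in the following form, compare \cite{BCPW19,Nov24}. Let
\[
\chi(s)=\frac{15}{16}\int_{-1}^1(1-z^2)^2\cos(sz)\,\dif z,\qquad \chi_\ell=\chi(\ell\sqrt{-\Delta}).
\]
Note that $|1-\chi(s)|\leq s^2$ and $|\chi(s)|\lesssim(1+s)^{-2}$ for $s\geq0$.

\begin{lemma}\label{l:khm}
For $u\in H\cap H^4$ we have $S(\ell;u)=-\frac45\ell\,\langle B(u),\chi_\ell u\rangle$.
\end{lemma}

\begin{proof}
Let $f=\dv(u\otimes u)$ and $Z_{ijl}(h)=\int\delta_hu^i\,\delta_hu^j\,\delta_hu^l\,\dif x$. Since
$\dv u=0$, we have $\partial_{h_l}Z_{ijl}=-(z_{ij}+z_{ji})$, where
\[
z_{ij}(h)=\int\big(f^i(x+h)u^j(x)+f^i(x)u^j(x+h)\big)\dif x.
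\]
Multiply by $m_{ij}(h)=(\ell^2-|h|^2)\delta_{ij}+h_ih_j$ and integrate over $|h|<\ell$. The full
symmetrization of $\partial_lm_{ij}$ vanishes, so only a boundary term remains on the left:
\[
4\pi\ell^4S(\ell;u)=-4\langle f,(m\mathbf 1_{|h|<\ell})*u\rangle.
\]
By rotation invariance, this convolution multiplies a divergence free mode of frequency $k$ by
$\int_{|h|<\ell}(\ell^2-h_2^2-h_3^2)\cos(|k|h_3)\dif h=\frac{4\pi}5\ell^5\chi(\ell|k|)$.
\end{proof}

\section{Averaged energy transfer}\label{sec:transfer}

We study $F(u)=\sum_k\varphi(|k|^2)|\hat u(k)|^2$ for two choices of the weight.
\begin{enumerate}[(I)]
\item $\varphi(K)=K^{-\delta}$ with $0<\delta\leq\sigma_*$. In this case we set $\Lambda=1$ and
$s=1-\alpha-\delta$.
\item $\varphi(K)=\varphi_0(K/\Lambda^2)$ with $\Lambda\geq1$. Here $0\leq\varphi_0\leq1$ is a fixed
smooth function which equals $1$ on $[0,1]$ and $0$ on $[4,\infty)$.
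\end{enumerate}
No constant will depend on $\Lambda$. In both cases $\partial_AF=0$ for every $A$. All series below
converge absolutely for $u\in H^4$.

\subsection{Triads}
A \emph{triad} is a set $T=\{\pm k_1,\pm k_2,\pm k_3\}$ with $k_1+k_2+k_3=0$ and $k_1,k_2$ linearly
independent. Let $B_T$ be the Galerkin truncation of $B$ to the modes in $T$, and let
$\cB_T\Phi=-\Phi'B_T$. Collinear divergence free modes do not interact, so $\cB=\sum_T\cB_T$.

The polynomial $\cB_TF$ is linear in each of the three mutually orthogonal groups of real variables
attached to $\pm k_1,\pm k_2,\pm k_3$. It is therefore harmonic in every $u_O$. By Section
\ref{sec:L} it is an eigenfunction of $\cL$. Writing $K_i=|k_i|^2$, we have
\begin{equation}\label{theta}
\cL\cB_TF=-\theta_T^{-1}\cB_TF,\qquad 1-2\eta\leq\theta_T(K_1^\alpha+K_2^\alpha+K_3^\alpha)\leq1.
\end{equation}
The first corrector is $F_1=\sum_T\theta_T\cB_TF$. It satisfies $\cL F_1=-\cB F$, and
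\begin{equation}\label{BF1}
\cB F_1=\cQ^{\rm nr}+\sum_T\theta_T\cB_T^2F,\qquad
\cQ^{\rm nr}=\sum_{T'\neq T}\theta_T\cB_{T'}\cB_TF.
\end{equation}
A monomial of $\cB_{T'}\cB_TF$ has frequencies $k_1,k_2,l_1,l_2$, where $(k_1,k_2,k_3)$ and
$(l_1,l_2,-k_3)$ are zero sum triples from $T$ and $T'$. If two of these four frequencies are opposite,
then $\{l_1,l_2\}=\{-k_1,-k_2\}$ and $T'=T$. Hence \emph{no monomial of $\cQ^{\rm nr}$ contains two
opposite frequencies}.

The polynomial $\cB_T^2F$ is a sum of three terms, each quadratic in two of the three groups of
variables. For linearly independent $p,q$ let $T=\{\pm p,\pm q,\pm(p+q)\}$, and let $r_{p,q}$ be the
term of $\theta_T\cB_T^2F$ which involves $\pm p$ and $\pm q$. Put $r_{p,q}=0$ if $p,q$ are collinear.
Given $L\geq4$, we split
\[
\sum_T\theta_T\cB_T^2F=\frac14\sum_{p,q}r_{p,q}=\cQ^{\rm near}+\cQ^{\rm far},
\]
where $\cQ^{\rm near}$ contains the pairs with $L^{-1}\leq|p|/|q|\leq L$. A bar will denote the average
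over independent Haar distributed rotations of all the spaces $H_O$. The \emph{averaged transfer} is
\begin{equation}\label{K}
\cK=\overline{\cQ^{\rm near}}+\cQ^{\rm far}.
\end{equation}

From now on $P=|p|^2$, $Q=|q|^2$, $K=|p+q|^2$, and $\zeta=(p\cdot q)^2/(PQ)$. Define
\begin{equation}\label{h}
h_\varphi=\Big(P+Q+\frac{(Q-P)^2}K\Big)\big(\varphi(K)-\varphi(Q)\big)
+\Big(P+\frac{(Q-P)(Q-K)}K\Big)\big(\varphi(Q)-\varphi(P)\big).
\end{equation}

\begin{lemma}\label{l:wick}
Let $p\in O$ and $q\in O'$ be linearly independent. Then
\[
\overline{r_{p,q}}=\omega_{O,O'}\,\theta_T\,(1-\zeta)\,h_\varphi(P,Q,K)\,
\frac{\|u_O\|_2^2}{\#O}\frac{\|u_{O'}\|_2^2}{\#O'},
\]
where $\omega_{O,O'}=1$ if $O\neq O'$, and $\omega_{O,O}=d_O/(d_O+2)$.
\end{lemma}

\begin{proof}
By homogeneity, the average is $\omega_{O,O'}$ times the expectation for independent isotropic Gaussian
vectors in the spaces $H_O$ with the same mean square norms. Let $(k_1,k_2,k_3)=(p,q,-p-q)$, let $n$ be
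a unit normal to their plane, and let $\varpi=n\cdot(k_1\times k_2)$. Write
\[
\hat u(k_j)=i\,a_j\,\frac{n\times k_j}{|k_j|}+b_j\,n.
\]
Under the Gaussian law $a_j,b_j$ are independent circular complex Gaussians of variance $n_j/2$, where
$n_1=\|u_O\|_2^2/\#O$ and $n_2=\|u_{O'}\|_2^2/\#O'$.

The system $\dot u=-B_T(u)$ is a truncation of the planar Euler equations for the horizontal velocity,
coupled to a transport equation for $u\cdot n$. With $*$ denoting complex conjugation, it consists of
\[
\dot a_1^*=\frac{\varpi(K_3-K_2)}{\sqrt{K_1K_2K_3}}\,a_2a_3,\qquad
\dot b_1^*=\varpi\Big(\frac{a_2b_3}{\sqrt{K_2}}-\frac{a_3b_2}{\sqrt{K_3}}\Big)
\]
and their cyclic permutations. This vector field is a sum of four fields of the form
\[
\dot z_1^*=\gamma_1z_2z_3,\qquad \dot z_2^*=\gamma_2z_3z_1,\qquad \dot z_3^*=\gamma_3z_1z_2,
\]
with real $\gamma_j$. They act on $(a_1,a_2,a_3)$, $(a_1,b_2,b_3)$, $(b_1,a_2,b_3)$ and
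$(b_1,b_2,a_3)$. The cross terms in $\cB_T^2F$ have mean zero, since the six phases are independent.
Along a single field, with $\varphi_j=\varphi(K_j)$,
\[
\frac{\dif^2}{\dif t^2}\,2\sum_j\varphi_j|z_j|^2
=4\Big(\sum_j\varphi_j\gamma_j\Big)
\big(\gamma_1|z_2z_3|^2+\gamma_2|z_3z_1|^2+\gamma_3|z_1z_2|^2\big).
\]
Hence the expectation of $\theta_T^{-1}r_{p,q}$ equals $n_1n_2\varpi^2$ times
\[
\frac{P-Q}{PQK}\big[\varphi_1(Q-K)+\varphi_2(K-P)+\varphi_3(P-Q)\big]
+\frac{\varphi_3-\varphi_2}P+\frac{\varphi_3-\varphi_1}Q.
\]
This expression is $h_\varphi/(PQ)$, and $\varpi^2=PQ(1-\zeta)$.
\end{proof}

\subsection{The sign of the transfer}

\begin{proposition}\label{p:sign}
There are absolute constants $L\geq4$ and $\delta_0\in(0,\frac1{50}]$ such that the following holds for
$1-\delta_0\leq\alpha<1$ and $0<\eta\leq\delta_0$. In case {\rm(I)},
\begin{equation}\label{sign}
\cK\leq-c\,M_s.
\end{equation}
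In case {\rm(II)}, for $\sigma_*<\sigma\leq\frac12$,
\begin{equation}\label{Kupper}
|\cK|\lesssim\Lambda^{-4(\sigma-\sigma_*)}\|u\|_{H^\sigma}^4.
\end{equation}
\end{proposition}

\begin{proof}
All constants in this proof are absolute. By symmetry we may assume $|p|\leq|q|$.

\emph{Step 1: upper bounds.} Since $B_T$ conserves energy, $\cB_TF$ does not change if $\varphi$ is
replaced by $\varphi-\varphi(Q)$. Its coefficients are therefore bounded by
\begin{equation}\label{coef}
C|p|\,|\varphi(P)-\varphi(Q)|+C|p+q|\,|\varphi(K)-\varphi(Q)|\lesssim|p|.
\end{equation}
A second application of $\cB_T$ costs a factor $C|q|$, and $\theta_T\leq|q|^{-2\alpha}$. Thus, in both cases,
\begin{equation}\label{rbound}
|r_{p,q}|\lesssim|p||q|^{1-2\alpha}|\hat u(p)|^2|\hat u(q)|^2.
\end{equation}
After summation over a pair of orbits, the right side is invariant under the rotations, so it also bounds
the corresponding sum of averages. In case (II), $r_{p,q}=0$ unless $|q|\geq\Lambda/2$. Moreover
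$|p||q|^{1-2\alpha}\leq|q|^{-4(\sigma-\sigma_*)}(|p||q|)^{2\sigma}$. This proves \eqref{Kupper}.

In case (I), if $|q|\geq4|p|$, the left side of \eqref{coef} is at most
$C\delta|p|^{1-2\delta}\log(|q|/|p|)$. Hence
\[
|r_{p,q}|\lesssim\delta\,(|p||q|)^s\,(|p|/|q|)^{1/2}|\hat u(p)|^2|\hat u(q)|^2.
\]
Summing over dyadic shells with Young's convolution inequality, we get
\begin{equation}\label{far}
|\cQ^{\rm far}|\leq C_1\delta L^{-1/2}M_s.
\end{equation}

\emph{Step 2: comparable frequencies.} Let $\log_\delta K=(1-K^{-\delta})/\delta$ and $\log_0=\log$.
Consider
\[
\Psi_{\alpha,\delta}(P,Q,K)=\frac{(1-\zeta)\,h_{\log_\delta}(P,Q,K)}{P^\alpha+Q^\alpha+K^\alpha},
\qquad\zeta=\frac{(K-1)^2}{4PQ},
\]
on the compact set given by $P+Q=1$, $L^{-2}Q\leq P\leq Q$ and $\zeta\leq1$. On this set
$1-\zeta\leq2K$ and $(Q-P)^2\leq2K$. So $\Psi_{\alpha,\delta}\to0$ as $K\to0$, uniformly in $\alpha$ and
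$\delta$. It follows that $\Psi_{\alpha,\delta}$ is bounded and converges uniformly to $\Psi_{1,0}$ as
$(\alpha,\delta)\to(1,0)$.

Let $O,O'$ be orbits with $k_O\leq k_{O'}\leq Lk_O$. Put $\Sigma=k_O^2+k_{O'}^2$ and
$v=4k_O^2k_{O'}^2/\Sigma^2\geq L^{-2}$. By Lemma \ref{l:wick}, \eqref{theta} and scaling,
\[
\sum_{p\in O,\,q\in O'}\overline{r_{p,q}}
=-\delta\,\omega_{O,O'}\,\Sigma^s\,\|u_O\|_2^2\|u_{O'}\|_2^2\;m_{O,O'}.
\]
Here $m_{O,O'}$ is the mean over $O\times O'$ of
$\vartheta_{p,q}\Psi_{\alpha,\delta}(P/\Sigma,Q/\Sigma,K/\Sigma)$, with $1-2\eta\leq\vartheta_{p,q}\leq1$.
Collinear pairs contribute zero on both sides.

The matrix $\sum_{q\in O'}q\otimes q$ is invariant under signed permutations, so it is a multiple of the
identity. Therefore the mean of $\zeta$ over $O\times O'$ is $1/3$. The map $q\mapsto-q$ preserves $O'$ and
exchanges the two values $K/\Sigma=1\pm\sqrt{v\zeta}$. By Lemma \ref{l:ineq}, the mean of $\Psi_{1,0}$ is at
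least $\frac12\cdot\frac{2a-b}3\geq\frac v{120}$. If $\delta_0$ is small in terms of $L$, we conclude that
$m_{O,O'}\geq v/240$ for all these pairs of orbits.

In particular, every pair of orbits contributes a nonpositive amount to $\overline{\cQ^{\rm near}}$. If $O$
and $O'$ lie in the same dyadic shell, then $k_{O'}\leq2\sqrt3\,k_O$ and $v\geq1/4$. Keeping only these pairs
gives $\overline{\cQ^{\rm near}}\leq-c_1\delta M_s$, with $c_1$ independent of $L$. We first choose $L$ so that
$C_1L^{-1/2}\leq c_1/2$, and then choose $\delta_0$. Together with \eqref{far}, this yields
$\cK\leq-\frac12c_1\delta M_s$.
\end{proof}

\section{Construction and properties of stationary solutions}\label{sec:stationary}

\subsection{Notations and the main estimates}
Let $\cD=\nu\|\nabla u\|_2^2$, $M=M_{\sigma_*}$, $y_N=\|\Delta_Nu\|_{24}^{24}$, and
\[
R=U^{-24}\sum_NN^{\sigma_*}y_N,\qquad R_0=U^{-24}\sum_NN^{\sigma_*-2\alpha}y_N.
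\]
By H\"older's inequality,
\begin{equation}\label{elem}
\rho^{24}\lesssim R,\qquad U^4\lesssim1+M.
\end{equation}
Since $y_N\leq C(N)U^{24}$ for each fixed $N$, we also have
\begin{equation}\label{R0}
R_0\leq bR+C(b)\qquad\text{for every }b>0.
\end{equation}
We call a functional \emph{regular} if it is of class $C^2$ on $H\cap L^{24}$, with derivatives bounded and
uniformly continuous on bounded sets. Solutions are It\^o processes in $H^2\subset L^{24}$, so It\^o's formula
applies to regular functionals.

The first estimate replaces the true flux $\cB F$ by the averaged transfer $\cK$.

\begin{proposition}\label{p:corr}
In cases {\rm(I)} and {\rm(II)} there is a regular functional $X$, independent of $\nu$, such that
$|X|\lesssim U^2(1+R_0^{1/2})$ and, for $m=0$ and $m=24$,
\[
\cG(U^mX)=U^m\big(-\cB F+(\kappa U)^{-1}\cK+\cE_m\big),
\]
where
\[
|\cE_m|\leq\Lambda^{-1/10}\Big(C\kappa^{-2}U^3(1+R)+C\cD(1+R_0^{1/2})+C_*U^2(1+R^{1/2})\Big).
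\]
\end{proposition}

In case (I) the viscosity decreases both $U$ and $F$, so
$\cG(U^{24}F)\leq U^{24}\cB F+C_*U^{24}$. With \eqref{sign}, this gives
\begin{equation}\label{V1}
\begin{aligned}
\cG\big(U^{24}(F+X)\big)\leq{}&-c\kappa^{-1}U^{23}M_s+C\kappa^{-2}U^{27}(1+R)\\
&+CU^{24}\cD(1+R_0^{1/2})+C_*U^{26}(1+R^{1/2}).
\end{aligned}
\end{equation}
The second estimate absorbs these errors. Put
\[
Y=U^{27}(1+R)+U^{23}M+U^{24}\cD(1+R_0).
\]

\begin{proposition}\label{p:lyap}
There is $\kappa_0=\kappa_0(\alpha,\eta)$ with the following property. For $\kappa\geq\kappa_0$ there is a
regular functional $V$, independent of $\nu$, such that
\[
V\geq c_*U^{26}(1+R_0),\qquad \cG V\leq C_*-c_*Y\qquad\text{on }H\cap H^4,\text{ for all }\nu\in(0,1].
\]
\end{proposition}

Both propositions are proved in Section \ref{sec:estimates}. We first draw their consequences.

\subsection{Proof of Proposition \ref{p:exist}}
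The map $u\mapsto B(u)+(1+\eta)\sum_O\Gamma_O(u)u_O$ is Lipschitz on bounded sets from $H^4$ to
$H^{4-2\alpha}$. The diffusion coefficient of \eqref{1} is Lipschitz on bounded sets from $H^4$ to the
Hilbert--Schmidt operators with values in $H^{4-\alpha}$. For $t\leq1$, the semigroup $e^{\nu t\Delta}$ maps
these two spaces to $H^4$ with norms $C_\nu t^{-\alpha}$ and $C_\nu t^{-\alpha/2}$. Since $\alpha<1$, the
standard truncation and contraction argument with the factorization method \cite[Chapter 7]{DZ14} applies. It
gives a unique solution up to each time $\tau_n=\inf\{t:\|u(t)\|_{H^4}\geq n\}$. The solutions of the
truncated equations depend continuously on $u_0$.

By Proposition \ref{p:lyap} and \eqref{elem},
\begin{equation}\label{serrin}
\E\int_0^{t\wedge\tau_n}\|u\|_{12}^{24}\,\dif r\leq C_*(V(u_0)+t).
\end{equation}
The noise $\cN$ does not appear in the equation for $\|\Pi_Nu\|_{H^4}^2$. Letting $N\to\infty$ in that
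equation shows that $u\in L^2(0,t\wedge\tau_n;H^5)$ and that the usual $H^4$ energy identity holds. By the
product estimate and interpolation,
\[
|\langle B(u),u\rangle_{H^4}|\lesssim\|u\|_{12}\|u\|_{W^{4,12/5}}\|u\|_{H^5}
\lesssim\|u\|_{12}\|u\|_{H^4}^{3/4}\|u\|_{H^5}^{5/4}.
\]
So this term is at most $\frac\nu2\|u\|_{H^5}^2+C_\nu\|u\|_{12}^{8/3}\|u\|_{H^4}^2$. It\^o's formula and
\eqref{serrin} give
\[
\E\log\big(1+\|u(t\wedge\tau_n)\|_{H^4}^2\big)
+\nu\E\int_0^{t\wedge\tau_n}\frac{\|u\|_{H^5}^2}{1+\|u\|_{H^4}^2}\dif r\leq C_{\nu,u_0}(1+t).
\]
Hence $\tau_n\to\infty$ almost surely, and the Feller property follows from that of the truncated equations.
By interpolation, the sublevel sets of $\|u\|_2^2+\|u\|_{H^5}^2/(1+\|u\|_{H^4}^2)$ are bounded in $H^5$. The time
averaged laws are therefore tight on $H^4$. The Krylov--Bogoliubov argument gives an invariant measure, and its
ergodic decomposition gives an ergodic one. \qed

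\subsection{Proof of Theorem \ref{thm:main}}
Let $u$ be a stationary solution. Its fixed-time law $\mu$ is invariant. We use the following standard fact.

\begin{lemma}\label{l:stat}
Let $\Phi$ be regular and bounded from below. Suppose that $\cG\Phi\leq g-f$, where $f,g\geq0$ are measurable.
Then $\int f\,\dif\mu\leq\int g\,\dif\mu$.
\end{lemma}

\begin{proof}
We may assume $\Phi\geq0$. Let $A_tf(u_0)=t^{-1}\E\int_0^tf(u(r))\dif r$ for the solution starting at $u_0$.
It\^o's formula up to $\tau_n$ and monotone convergence give $A_tf\leq\Phi/t+A_tg$. Hence
$A_t(f\wedge j)\leq j\wedge(\Phi/t)+A_tg$ for every $j>0$. Integrate against $\mu$, and let $t\to\infty$ and then
$j\to\infty$.
\end{proof}

With $\Phi=V$ we obtain
\begin{equation}\label{EY}
\E Y\leq C_*,\qquad\text{and hence}\qquad \E\|u\|_{12}^{24}+\E\sum_NN^{\sigma_*}y_N\leq C_*.
\end{equation}
This contains the upper bound on the energy. Next, $\cN$ does not contribute to It\^o's formula for $\|u\|_2^2$ or
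for $\langle u,\chi_\ell u\rangle$. By \eqref{EY}, the remaining drifts are integrable and the stochastic integrals
are martingales. Stationarity gives the formula for $\varepsilon$ in \eqref{zeroth}, and
\[
\E\langle B(u),\chi_\ell u\rangle
=\frac12\E\sum_i\langle G_i,\chi_\ell G_i\rangle+\nu\E\langle\Delta u,\chi_\ell u\rangle.
\]
By the two bounds on $\chi$,
\begin{equation}\label{flux}
\big|\E\langle B(u),\chi_\ell u\rangle-\varepsilon\big|
\lesssim\ell^2\E\|G(u)\|_{HS(H^1)}^2+\nu\ell^{-2}\E\|u\|_2^2\leq C_*(\ell^2+\nu\ell^{-2}).
\end{equation}
In view of Lemma \ref{l:khm}, this is \eqref{45}.

Finally, fix $\ell$ and then $\nu_0$ so that the error in \eqref{flux} is at most $\varepsilon_0/2$. Since
$|\langle B(u),\chi_\ell u\rangle|\lesssim\ell^{-1}\|u\|_4^2\|u\|_2$, the Cauchy--Schwarz inequality and
\eqref{EY} give $\E\|u\|_2^2\geq c_*$. \qed

\subsection{Proof of Theorem \ref{thm:spec}}
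Let $\sigma<\sigma_*$. Take case (I) with $\delta$ so small that $s>2\sigma$. Then
$\|u\|_{H^\sigma}^4\lesssim M_s$. The functional $\Phi=U^{24}(F+X)+C_*V$ is nonnegative if $C_*$ is large. By
\eqref{V1} and Proposition \ref{p:lyap}, it satisfies $\cG\Phi\leq C_*Y-c_*M_s$. Lemma \ref{l:stat} and
\eqref{EY} give the upper bound.

Let $\sigma_*<\sigma\leq\frac12$ and take case (II). Then
\[
\cG F\geq\cB F-8\nu\Lambda^2\|u\|_2^2+2\varepsilon_0-C_*\Lambda^{-2}.
\]
For every $b>0$, the functional $\Phi=bV-F-X$ is bounded from below. By Propositions \ref{p:corr} and
\ref{p:lyap} and by \eqref{Kupper},
\[
\cG\Phi\leq bC_*+C_*(\nu\Lambda^2+\Lambda^{-1/10})Y
+C\Lambda^{-4(\sigma-\sigma_*)}\|u\|_{H^\sigma}^4-2\varepsilon_0.
\]
We apply Lemma \ref{l:stat} and let $b\to0$:
\[
2\varepsilon_0\leq C_*(\nu\Lambda^2+\Lambda^{-1/10})+C\Lambda^{-4(\sigma-\sigma_*)}\E\|u\|_{H^\sigma}^4.
\]
Choose $\Lambda=c_*\nu^{-1/2}$. If $c_*$ and then $\nu_0$ are small, the first term on the right is at most
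$\varepsilon_0$. The lower bound follows. \qed

\subsection{Proof of Corollary \ref{c:euler}}
The sublevel sets of $\sum_NN^{\sigma_*}y_N$ are compact in $H\cap L^{12}$, so $(\mu_n)$ is tight by \eqref{EY}.
Let $\Phi$ be as in the statement. Lemma \ref{l:stat}, applied to $\pm\Phi$, gives
$\int\cG\Phi\,\dif\mu_n=0$ for the generator with viscosity $\nu_n$. Each term of $\cG\Phi$ is continuous on
$H\cap L^{12}$ and bounded by a multiple of $1+\|u\|_{12}^{12}$. The same holds for $S(\ell;\cdot)$ and
$\|G\|_{HS(H)}^2$. By \eqref{EY} these functions are uniformly integrable. We may thus pass to the limit in this
identity and in \eqref{45}. \qed

\section{Proof of the main estimates: Propositions \ref{p:corr} and \ref{p:lyap}}\label{sec:estimates}

We use throughout that $\alpha\geq49/50$.

\subsection{Estimate of the correctors}
We have
\[
|\cB F(\Pi_Nu)|\lesssim\|\Pi_Nu\|_3^2\,\|\nabla\varphi(-\Delta)\Pi_Nu\|_3\lesssim N\|u\|_3^3.
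\]
Let $F_{1,N}$ be the level $N$ part of $F_1$. By \eqref{theta} and Lemma \ref{l:L},
\begin{equation}\label{F1}
[F_{1,N}]_3\lesssim N^{1-2\alpha}\log(2N)\lesssim N^{-19/20},\qquad [\cB F_{1,N}]_6\lesssim N^{1/20}.
\end{equation}
Let $\cQ_N$ be the level $N$ part of
\[
\cB F_1-\cK=\cQ^{\rm nr}+\big(\cQ^{\rm near}-\overline{\cQ^{\rm near}}\big).
\]
A monomial of $F_{1,N'}$ has two frequencies with $|k|_\infty>N'/4$, and $\cB$ replaces only one factor. Hence
only the terms $\cB F_{1,N'}$ with $N'\leq2N$ contribute at level $N$. By \eqref{rbound}, the level $N$ part of
$\cK$ is at most $CN^{2-2\alpha}\|u\|_2^4$ in absolute value. Therefore $[\cQ_N]_6\lesssim N^{1/20}$.

We claim that $\cQ_N$ is a sum of eigenfunctions of $\cL$ with eigenvalues at most $-cN^{2\alpha}$. A level $N$
monomial of $\cQ^{\rm nr}$ contains no opposite frequencies.So it is an eigenfunction of $\sum_Ok_O^{2\alpha}\cL_O^{\rm ph}$ with eigenvalue at most $-(N/2)^{2\alpha}$. The
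remaining part of $\cL$ is nonpositive and commutes with this operator. Next, the level $N$ part of
$\cQ^{\rm near}-\overline{\cQ^{\rm near}}$ is a sum of polynomials with zero Haar average, each depending on at most
two orbits with $k_O\geq N/(2L)$. For these we use the spectral gap of the spherical Laplacians, and the claim holds
with $c=\eta(2L)^{-2}$.

By Lemma \ref{l:L}, the polynomials $F_{2,N}=-\cL^{-1}\cQ_N$ satisfy
\begin{equation}\label{F2}
[F_{2,N}]_6\lesssim N^{-19/10},\qquad [\cB F_{2,N}]_{12}\lesssim N^{-9/10}.
\end{equation}
The second corrector is $F_2=\sum_NF_{2,N}$. We define
\[
X=\frac{F_1}{\kappa U}+\frac{F_2}{(\kappa U)^2}.
\]
This functional is regular, because $F_1$ and $F_2$ are continuous polynomials on $L^6$.

In case (II), $\cB_TF=0$ if all frequencies of $T$ have length at most $\Lambda$. So in both cases $F_{1,N}$ and
$F_{2,N}$ vanish unless $N\gtrsim\Lambda$. Each series in this subsection and the next has terms bounded by a multiple
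of $N^{-1/10}$, which produces the factor $\Lambda^{-1/10}$.

Since $y_N\leq N^2U^{24}R_0$, we have $\|\Pi_Nu\|_{24}\lesssim N^{1/12}UR_0^{1/24}$. Inserting this in \eqref{F1}
and \eqref{F2}, we find
\begin{equation}\label{size}
U^{-3}|F_1|+U^{-4}|F_2|\lesssim\Lambda^{-1/10}(1+R_0^{1/2}).
\end{equation}

\subsection{Proof of Proposition \ref{p:corr}}
The bound on $X$ follows from \eqref{size}. Since $\cL F_1=-\cB F$ and $\cL F_2=\cK-\cB F_1$,
\[
(\cB+\kappa U\cL)(U^mX)=U^m\Big(-\cB F+\frac{\cK}{\kappa U}+\frac{\cB F_2}{(\kappa U)^2}\Big).
\]
We estimate the last term and the remaining terms of \eqref{gen}.

\subsubsection{The conservative terms}
By \eqref{F1}, \eqref{F2} and Lemma \ref{l:L},
\[
\frac{|\cB F_2|}{(\kappa U)^2}+\kappa^{-1}U\rho^{12}|\cL^0X|
\lesssim\Lambda^{-1/10}\kappa^{-2}U^3(\rho^5+\rho^{15}+\rho^{16})
\lesssim\Lambda^{-1/10}\kappa^{-2}U^3(1+R).
\]

\subsubsection{The viscous term}
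We have $\nu U'(u)\Delta u=-\cD/U$. By \eqref{size}, the derivatives which fall on powers of $U$ contribute at most
$C\Lambda^{-1/10}\cD(1+R_0^{1/2})$ to $|\cE_m|$.

The polynomials $F_{1,N}'(u)\Delta u$ and $F_{2,N}'(u)\Delta u$ have level $N$. By Bernstein's inequality, their norms
$[\cdot]_3$ and $[\cdot]_6$ are at most $CN^{21/20}$ and $CN^{1/10}$ respectively. Each of their monomials has two
frequencies with $|k|_\infty>N/8$. Write $\Pi_Nu=\Pi_{N/8}u+w$ and expand the symmetric multilinear forms. Only the
terms with at least two factors $w$ survive. Now $\|w\|_2\lesssim N^{-1}\|\nabla u\|_2$, and
\[
\|w\|_3\lesssim\|w\|_2^{3/5}(U\rho)^{2/5},\qquad \|w\|_6\lesssim\|w\|_2^{1/5}(U\rho)^{4/5}.
\]
Using $\nu\leq1$, we obtain
\[
\frac\nu U|F_{1,N}'(u)\Delta u|\lesssim N^{-3/20}\cD^{3/5}U^{4/5}\rho^{9/5},\qquad
\frac\nu{U^2}|F_{2,N}'(u)\Delta u|\lesssim N^{-3/10}\cD^{1/5}U^{8/5}\rho^{18/5}.
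\]
By Young's inequality, their sum over $N$ is at most $C\Lambda^{-1/10}(\cD+U^2\rho^{9/2})$. This is admissible
because $\rho^{12}\lesssim R^{1/2}$.

\subsubsection{The forcing term}
We have $|U'(u)g|\leq\|g\|_2$ and $|U''(u)(g,g)|\leq U^{-1}\|g\|_2^2$. By \eqref{F1}, \eqref{F2} and polarization,
\[
\sum_i|(U^mX)''(u)(G_i,G_i)|\lesssim\Lambda^{-1/10}U^m(1+\rho^4)\sum_i\|G_i\|_{12}^2
\leq C_*\Lambda^{-1/10}U^m(1+R^{1/2}).
\]
This completes the proof. \qed

\subsection{Estimate of the concentration}

\begin{lemma}\label{l:conc}
For all $\kappa\geq1$,
\[
\cG(U^{26}R_0)\leq-c\kappa U^{27}R-2U^{24}\cD R_0+C\kappa U^{23}(1+M)+C_*U^{24}(1+R_0).
\]
\end{lemma}

\begin{proof}
Put $\Gamma_N=U(\kappa N^{2\alpha}+\kappa^{-1}\rho^{12})$. We first estimate $\cG y_N$. The viscous term is
nonpositive. By Lemma \ref{l:bern}, the drift in \eqref{noise} contributes at most $-c\Gamma_Ny_N$. By
\eqref{pointwise}, the quadratic variation of $\cN$ contributes at most $C\Gamma_Ny_N^{11/12}e_N$. The force
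contributes at most $C_*y_N^{11/12}$.

The convective term contributes at most $Cy_N^{23/24}\|\Delta_NB(u)\|_{24}$. The inequality between arithmetic and
geometric means gives
\[
\Gamma_N\geq U(\kappa N^{2\alpha})^{5/6}(\kappa^{-1}\rho^{12})^{1/6}\geq UN^{13/8}\rho^2.
\]
Hence, by Bernstein's inequality,
\[
\|\Delta_NB(u)\|_{24}\lesssim N^{11/8}\|u\otimes u\|_6\lesssim N^{11/8}U^2\rho^2\leq N^{-1/4}U\,\Gamma_N.
\]
Young's inequality now yields
\begin{equation}\label{yN}
\cG y_N\leq-c\Gamma_Ny_N+C\Gamma_N\big(e_N^{12}+N^{-6}U^{24}\big)+C_*.
\end{equation}

Recall that $U^{26}R_0=U^2\sum_NN^{\sigma_*-2\alpha}y_N$. We multiply \eqref{yN} by $U^2N^{\sigma_*-2\alpha}$ and
sum over $N$. Using $e_N^{12}\leq U^{20}e_N^2$, we get the upper bound
\[
-c\kappa U^{27}R+C\kappa(U^{23}M+U^{27})+CU^{27}\rho^{12}+C_*U^2.
\]
By \eqref{elem}, and after changing $c$ and $C$, this is at most $-c\kappa U^{27}R+C\kappa U^{23}(1+M)+C_*U^2$.

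Since $\cG U^2=-2\cD+\|G\|_{HS(H)}^2$, the factor $U^2$ contributes at most $(C_*-2\cD)U^{24}R_0$. Only $W$ enters the
cross variation of $U^2$ and $y_N$, which is therefore at most
$C_*Uy_N^{23/24}\leq C_*(U^{24}+y_N)$. Summing these bounds proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{p:lyap}}
Take case (I) with $\delta=\sigma_*$, so that $s=\sigma_*$ and $M_s=M$. For a constant $\bar C$ to be chosen, define
\[
V=U^{24}(F+X)+\kappa^{-5/2}U^{26}R_0+\bar CU^{26}.
\]
Note that $\cG U^{26}\leq-26U^{24}\cD+C_*U^{24}$. Adding \eqref{V1} and Lemma \ref{l:conc}, we obtain
\begin{align*}
\cG V\leq{}&-\big(c\kappa^{-1}-C\kappa^{-3/2}\big)U^{23}M
-\big(c\kappa^{-3/2}-C\kappa^{-2}\big)U^{27}R\\
&-\big(26\bar C+2\kappa^{-5/2}R_0-C(1+R_0^{1/2})\big)U^{24}\cD\\
&+C_*(1+\bar C)U^{26}(1+R^{1/2})+C_*U^{24}R_0.
\end{align*}
Here we used $U^{27}\lesssim U^{23}(1+M)$.

The constants $c$ and $C$ depend only on $\alpha$ and $\eta$. We choose $\kappa_0$ so that both brackets in the first
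line are positive for $\kappa\geq\kappa_0$. Given $\kappa$, we choose $\bar C$ so large that the bracket in the second
line is at least $\kappa^{-5/2}(1+R_0)$ and that $V\geq\frac12\kappa^{-5/2}U^{26}(1+R_0)$. The latter is possible since
$F\geq0$ and $|X|\lesssim U^2(1+R_0^{1/2})$.

By \eqref{elem} we have $U^{27}\lesssim1+U^{23}M$, so the first two lines are at most $C_*-c_*Y$. By Young's inequality
and \eqref{R0}, the third line is at most $bU^{27}(1+R)+C_*(b)$ for every $b>0$. Taking $b$ small gives
$\cG V\leq C_*-c_*Y$. \qed

\appendix

\section{An elementary inequality}\label{app}

\begin{lemma}\label{l:ineq}
Let $0<P\leq Q$ with $P+Q=1$. Put $v=4PQ$ and $g(K)=h_{\log}(P,Q,K)/(1+K)$, with $h$ as in \eqref{h}. There are
$a,b\geq0$, depending only on $P$, such that $2a-b\geq v/20$ and, for $0\leq\zeta<1$ and $t=\sqrt{v\zeta}$,
\[
(1-\zeta)\big(g(1+t)+g(1-t)\big)\geq a(1-\zeta)-b\zeta.
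\]
\end{lemma}

\begin{proof}
Let $x=Q-P$, so that $v=1-x^2$. Define
\[
a=2P^2\log\frac1P+2Q^2\log\frac1Q,\qquad
\lambda=x\Big(Q\log\frac1P-P\log\frac1Q\Big).
\]
A decomposition into partial fractions gives
\[
g(K)=\frac{x^2\log K+\lambda}{K}+\frac{v\log K+a-2\lambda}{1+K}.
\]
From $\log(1/P)=\sum_{n\geq1}Q^n/n$ and the same series for $\log(1/Q)$, we get
\begin{equation}\label{al}
a\geq\frac v2+\frac{v^2}8,\qquad
\lambda=x\sum_{n\geq1}\frac{Q^{n+1}-P^{n+1}}n\geq(1+\log2)x^2+\frac56x^4.
\end{equation}
In the last step we kept the terms in $x$ and $x^3$ of $Q^{n+1}-P^{n+1}$, whose coefficients are all nonnegative.

Put $z=1-t^2\in[x^2,1]$ and $w=t^2/z$. Summing over $K=1\pm t$, we have
\begin{gather*}
\sum\frac1K=2+2w,\qquad 0\leq\sum\frac1{1+K}-1=\frac{t^2}{4-t^2}\leq\frac w4,\\
\sum\frac{\log K}K=-w\sum_{n\geq0}\Big(\frac1{n+1}+\frac2{2n+1}\Big)t^{2n}
\geq-w\Big(3+2\log\frac1z\Big),\\
\sum\frac{\log K}{1+K}=-\frac{t^2}{4-t^2}\sum_{n\geq0}\Big(\frac2{n+1}+\frac2{2n+1}\Big)t^{2n}\geq-w.
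\end{gather*}
The last two bounds follow by comparing Taylor coefficients, using $(4-t^2)/z=4+3t^2+3t^4+\cdots$ for the second one.
Hence
\[
g(1+t)+g(1-t)\geq a+w\Big[2\lambda-3x^2+\frac14\min(a-2\lambda,0)\Big]-w\Big[v+2x^2\log\frac1z\Big].
\]
The first bracket is nonnegative. Indeed $1+\log2>5/3$, so \eqref{al} gives $2\lambda\geq3x^2$ and
\[
\frac32\lambda+\frac a4-3x^2\geq\frac{10x^4-5x^2+1}8>0.
\]
Since $(1-\zeta)w=\zeta(1-x^2/z)\leq\zeta v$, we arrive at
\[
(1-\zeta)\big(g(1+t)+g(1-t)\big)\geq a(1-\zeta)-\zeta(v^2+\xi),\qquad
\xi=2x^2\Big(1-\frac{x^2}z\Big)\log\frac1z.
\]
We bound $\xi$ in two ways. First, $x^2(1-x^2/z)\leq z/4$ gives $\xi\leq1/(2e)<1/5$. Second, if $x>0$, then
$1-x^2/z\leq\log(z/x^2)$ gives $\xi\leq2(x\log x)^2\leq v^2/2$. We may therefore take
$b=v^2+\min(v^2/2,1/5)$. By \eqref{al},
\[
2a-b\geq v-\frac34v^2-\min\Big(\frac{v^2}2,\frac15\Big).
\]
The right side is at least $v/6$ for $v\leq2/3$, and at least $1/20$ for $2/3\leq v\leq1$.
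\end{proof}

\end{document}
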